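# The Erdős–Hajnal conjecture for caterpillars

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every caterpillar $T$, every $n$-vertex graph with no induced copy of $T$ has a clique or stable set of size $n^{\Omega(1)}$. This extends the recent theorem for paths. The proof rests on a general criterion: a hereditary class has the Erdős–Hajnal property if its members have long blockades of polynomial width whose pairs of blocks are nearly complete or nearly anticomplete. We also prove the conjecture for all chains.

## 1. Introduction

Write $|G|$ for the number of vertices of $G$ and $\hom(G)=\max\{\alpha(G),\omega(G)\}$. A graph is *$H$-free* if it has no induced copy of $H$. A hereditary class has the *Erdős–Hajnal (EH) property* if, for some $c>0$, all its members satisfy $\hom(G)\ge |G|^c$. A graph $H$ has this property if the class of $H$-free graphs does. Erdős and Hajnal [8] conjectured that every graph has it.

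### Previous results

The best general bound is $2^{\Omega(\sqrt{\log n\log\log n})}$, due to Bucić, Nguyen, Scott and Seymour [3]. The EH property is preserved by substitution [1], so the conjecture reduces to prime graphs. It is known for:

- the bull [5], $C_5$ [7] and $P_5$ [17];
- an infinite family of prime graphs $H$ in which both $H$ and $\overline H$ have a leaf [15];
- the E-graph and the Bird, by Huang, Ju and Zhou [11], and a further six-vertex graph, by Tran and Nguyen [19];
- all paths, by Nguyen [14] and independently by Huang, Zhou and Zhou [12];
- the subdivided claws $S_{1,2,t}$, with legs of lengths $1,2,t$, and the graphs $S'_{1,2,t}$ obtained from them by joining the first vertices of the legs of lengths 1 and 2 [14].

Nguyen also reports independent work on paths and other special cases by a team at Google, which I have not seen.

To my knowledge, paths and the trees $S_{1,2,t}$ were the only prime trees known to have the EH property. For arbitrary caterpillars [13] and forests [6], polynomial bounds were known when the complement is excluded as well.

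### New results

A *caterpillar* is a tree containing a path that meets every edge.

**Theorem 1.** *Every caterpillar, and every disjoint union of caterpillars, has the Erdős–Hajnal property.*

A *blockade* is a sequence of disjoint nonempty vertex sets, called blocks. Its *length* is the number of blocks, and its *width* is the smallest block size. It is *$\eta$-pure* if the edge density between any two blocks is at most $\eta$ or at least $1-\eta$.

Call a hereditary class $\mathcal C$ *pure* if there is an integer $d\geq1$ such that, for every integer $k\ge2$, every $G\in\mathcal C$ with $|G|\ge k^d$ has a $(1/k)$-pure blockade of length $k$ and width at least $k^{-d}|G|$. It suffices to check this for large $k$, since $k$ can be replaced by a fixed power of itself.

**Theorem 2.** *Every pure hereditary class has the Erdős–Hajnal property.*

The term "pure" is from [14], which uses a maximum-degree version and notes that it gives the bound $2^{(\log n)^{1-o(1)}}$ by the argument of [9]. Earlier deductions of a polynomial bound needed further information about the class [11, 12, 14, 16, 17].

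Theorem 2 applies in particular to every graph that is "nice" in the sense of [17]. Its converse for $H$-free graphs follows from the equivalence of the EH and polynomial Rödl properties [2]. So the Erdős–Hajnal conjecture for $H$ is equivalent to the purity of the class of $H$-free graphs.

Following [4], a *chain* is a graph with a vertex ordering $u_1,\dots,u_h$ such that each $u_{i+1}$ is either the only neighbour or the only non-neighbour of $u_i$ among $u_{i+1},\dots,u_h$.

**Theorem 3.** *Every chain has the Erdős–Hajnal property.*

Paths, $S_{1,2,t}$ and $S'_{1,2,t}$ are chains, so Theorem 3 also extends the results of [11, 12, 14].

### Method and credit

The starting point is the "wonderfulness" argument of Huang, Ju and Zhou [11]. They take a vertex with both neighbours and non-neighbours in many blocks, and show that the pattern graph of those blocks lies in a class already known to have the EH property.

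For general $H$ this argument fails, because the exceptional vertices in the blocks need not follow the pattern. We record the discrepancy as a second graph and repeat the argument inside the pattern. After boundedly many rounds, the discrepancies can be combined to build any prescribed graph. A single round resembles the "two-labeled lift" of [12].

We also use iterative sparsification [15–17], the minimal-counterexample argument of [7], sampling in the spirit of regularity for bounded VC-dimension (see [9]), and a form of the Gyárfás path argument [10].

The proofs rely on only two outside results. A set $X$ is *$\varepsilon$-restricted* if $G[X]$ or its complement has maximum degree at most $\varepsilon|X|$.

- **Rödl [18].** For every $H$ and $\varepsilon>0$ there is $\delta>0$ such that every $H$-free graph $G$ has an $\varepsilon$-restricted set of size at least $\delta|G|$.
- **Alon–Pach–Solymosi [1].** If $H_1$ and $H_2$ have the EH property, so does the graph obtained by substituting $H_2$ for a vertex of $H_1$.

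We write $G(x,y)=1$ if $xy$ is an edge of $G$, and $G(x,y)=0$ otherwise.

## 2. Pure classes have the Erdős–Hajnal property

### 2.1 Several graphs at once

Let $G_1,\dots,G_q$ be graphs on one vertex set, and let $(B_1,\dots,B_k)$ be a blockade. A *template* is a choice of values $\epsilon_s(i,j)=\epsilon_s(j,i)\in\{0,1\}$ for $s\in[q]$ and $i\ne j$. A pair $x\in B_i$, $y\in B_j$ with $i\neq j$ is *wrong* if $G_s(x,y)\ne\epsilon_s(i,j)$ for some $s$.

**Lemma 4.** *Let $\mathcal C$ be pure and $q\ge1$. There is an integer $d_q$ with the following property. Let $G_1,\dots,G_q\in\mathcal C$ have vertex set $V$, and let $k\ge2$ and $b\ge1$ be integers with $|V|\ge k^{d_q}b$. Then there are $k$ disjoint blocks of size $b$ and a template such that every vertex lies in at most $b/k$ wrong pairs.*

*Proof.* Consider the following weaker statement.

$(W_q)$: There is an integer $e\geq 1$ such that, whenever $|V|\ge k^e$, some blockade of length $k$ and width at least $k^{-e}|V|$ is $(1/k)$-pure in each of $G_1,\dots,G_q$.

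Statement $(W_1)$ holds with $e=d$, by purity. The next two steps complete an induction on $q$.

*Step 1: $(W_q)$ implies the lemma for $q$.* Put $d_q=e(q+5)+1$. Apply $(W_q)$ with $K=4qk^3\le k^{q+5}$ in place of $k$, and keep $k$ blocks. Each has size at least $2b$. Use the majority adjacencies as the template.

Choose independently a uniformly random $2b$-subset of each block. The expected number of wrong pairs among these subsets is at most
$$q\binom k2\frac{4b^2}{K}\le \frac{b^2}{2k}.$$
Fix a choice meeting this bound. In each subset, at most $b/2$ vertices lie in more than $b/k$ wrong pairs. Keep $b$ of the other vertices.

*Step 2: the lemma for $q-1$ implies $(W_q)$.* Put $m=4k^3$, $\beta=m^{-d}$ and $K=4k^2/\beta$. We may assume $|V|\ge K^{d_{q-1}}$. Apply the lemma to $G_1,\dots,G_{q-1}$ to get blocks $B_1,\dots,B_K$ of size $b=\lfloor |V|/K^{d_{q-1}}\rfloor$.

By purity, their union contains disjoint sets $A_1,\dots,A_k$, each of size at least $\beta Kb$, that form a $(1/m)$-pure blockade in $G_q$. Independently for each $j\in[k]$, choose an index $i_j$, taking the value $i$ with probability $|A_j\cap B_i|/|A_j|$. Put $A'_j=A_j\cap B_{i_j}$. We bound three bad events.

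- Two chosen indices coincide with probability at most $k^2/(\beta K)=1/4$.
- Some $A'_j$ has size less than $\beta b/(4k)$ with probability at most $1/4$.
- The expected density of the minority $G_q$-adjacency of $(A_j,A_{j'})$ inside $(A'_j,A'_{j'})$ is at most $1/m$. So it exceeds $1/k$ for some pair with probability at most $\binom k2k/m\le1/8$.

Fix a choice avoiding all three. For $G_1,\dots,G_{q-1}$, the density of wrong pairs between two new blocks is at most $(b/K)/(\beta b/(4k))=1/k$. Since $K$ and $1/\beta$ are bounded by fixed powers of $k$, this proves $(W_q)$. ∎

### 2.2 Sparsification

**Lemma 5.** *For every graph $H$ and integer $C\ge1$ there is $\gamma>0$ with the following property. Let $G$ be $H$-free, with $|G|\ge2$ and $\hom(G)\le|G|^\gamma$. Then there are integers $t\ge16$ and $b\ge1$, a set $W\subseteq V(G)$, and $G^*\in\{G,\overline G\}$ such that:*

1. *$|W|\ge t^Cb$;*
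2. *$W$ has no $t^{-4}$-restricted subset of size at least $b$;*
3. *for every $b$-subset $B\subseteq W$, at least $|W|/t^2$ vertices of $W\setminus B$ have at least one, but fewer than $b/2$, neighbours in $B$ in $G^*$.*

*Proof.* Let $\delta$ be given by Rödl's theorem for $\varepsilon=16^{-2}$. Choose an integer $D\ge C+1$ with $16^{-D}\le\delta$. Put $\tau=1/(8D)$ and $\gamma=\tau/3$.

Let $F$ be a smallest nonempty induced subgraph of $G$ with $\alpha(F)\omega(F)<|F|^\tau$. It exists because $G$ itself satisfies this inequality. Put $n=|F|$. Then $n\ge2$, so $n^\tau>2$ and $n>16^{2D}$.

Call $t\in\{16^{2^j}:j\ge0\}$ *admissible* if $t^{2D}\le n$ and $F$ has a $t^{-2}$-restricted set of size at least $t^{-D}n$. The number $16$ is admissible. Let $t$ be the largest admissible number, witnessed by $W_0$. Choose $G^*$ so that $G^*[W_0]$ has maximum degree at most $t^{-2}|W_0|$.

Since $|W_0|\ge t^2$, we have
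$$n^\tau>\hom(F)\ge\frac{|W_0|}{t^{-2}|W_0|+1}\ge t.$$
Hence $(t^2)^{2D}\le n$. As $t^2$ is not admissible, $F$ has no $t^{-4}$-restricted set of size at least $b:=\lceil t^{-2D}n\rceil$. This gives (2) for any $W\subseteq W_0$. Note also that
$$b\le2t^{-D}|W_0|\le |W_0|/t.$$

Start with $W=W_0$. While there is a $b$-subset $B\subseteq W$ such that fewer than $|W_0|/t$ vertices of $W\setminus B$ have a $G^*$-neighbour in $B$, record $B$ and delete both $B$ and those vertices from $W$. Each step deletes at most $2|W_0|/t$ vertices.

The recorded sets are pairwise anticomplete in $G^*$. If there were $t/4$ of them, the minimality of $F$ would give
$$\alpha(F)\omega(F)\ge\sum_B\alpha(F[B])\,\omega(F[B])\ge\frac t4\,b^\tau\ge\frac{t^{3/4}}4\,n^\tau\ge n^\tau,$$
a contradiction. So the process stops with $|W|\ge|W_0|/2\ge t^Db/4$, giving (1).

Finally, let $B$ be a $b$-subset of $W$. At least $|W_0|/t$ vertices of $W\setminus B$ have a $G^*$-neighbour in $B$. By counting edges, at most $2|W_0|/t^2$ of them have at least $b/2$ such neighbours. This gives (3). ∎

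### 2.3 A vertex that separates many pairs of twins

**Lemma 6.** *Let $\mathcal C$ be a pure class of $H$-free graphs, and let $q,L\ge1$ be integers. There is $\gamma>0$ with the following property. Let $G_1,\dots,G_q\in\mathcal C$ have vertex set $V$, where $|V|\ge2$ and $\hom(G_1)\le|V|^\gamma$. Then there are $m\ge2$ and distinct vertices $v,x_1,\dots,x_m,z_1,\dots,z_m$ such that:*

- (a) *$G_s(x_i,z_j)=G_s(x_i,x_j)$ for all $s$ and all $i\ne j$;*
- (b) *$G_1(v,x_i)\ne G_1(v,z_i)$ for all $i$;*
- (c) *$\hom(G_1[\{x_1,\dots,x_m\}])\le m^{1/L}$.*

*Proof.* Apply Lemma 5 to $G_1$ with $C=(5L+2)d_q$, obtaining $t,b,W,G^*$. Put $m=t^{5L}$ and $k=t^2m$. Lemma 4 gives blocks $B_1,\dots,B_k\subseteq W$ of size $b$, together with a template.

By Lemma 5(3) and averaging, some $v\in W$ has the property described there for at least $k/t^2=m$ blocks, say $B_1,\dots,B_m$. For each $i\le m$, let $z_i\in B_i$ be a $G^*$-neighbour of $v$.

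Now choose $x_i\in B_i$ in order. Require $x_i$ to be a $G^*$-non-neighbour of $v$ that forms no wrong pair with any $z_j$ ($j\ne i$) or any $x_j$ ($j<i$). There are more than $b/2$ non-neighbours, and at most $2mb/k<b/2$ are excluded, so this is possible. Properties (a) and (b) follow.

Suppose $t^5$ of the $x_i$ form a clique or stable set in $G_1$, and let $X$ be the union of their blocks. All pairs of these blocks have the same template value for $G_1$. So $G_1[X]$ or its complement has maximum degree at most $b+b/k\le t^{-4}|X|$. This contradicts Lemma 5(2), and proves (c). ∎

### 2.4 Proof of Theorem 2

A pure class omits some graph: with high probability, a large random graph has no $(1/3)$-pure pair of sets of any fixed linear size. It therefore suffices to prove, by induction on $h=|H|$, that every pure class $\mathcal C$ of $H$-free graphs has the EH property. This is trivial for $h\le2$.

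Let $V(H)=[h]$ with $h\geq 3$, and let $H'$ be obtained from $H$ by deleting a vertex. By induction, there is $\eta\in(0,1]$ such that every $H'$-free $G\in\mathcal C$ has $\hom(G)\ge|G|^\eta$. Suppose for a contradiction that $\mathcal C$ does not have the EH property.

**Step 1: stacking the twins.** Let $(G_S:S\subseteq[r])$ be graphs on a common vertex set $V$. For a map $\sigma:V\to2^{[r]}$, define a graph $G^\sigma$ on $V$ by
$$G^\sigma(x,y)=G_{\sigma(x)\cap\sigma(y)}(x,y).$$
Call the family an *$r$-system* if:

- **(S1)** $G^\sigma\in\mathcal C$ for every $\sigma$;
- **(S2)** whenever $c\in[r]$ and $X\subseteq V$ satisfy $G_{\{c\}}[X]=G_\emptyset[X]$, the graph $G_\emptyset[X]$ is $H'$-free.

Taking $\sigma$ constant shows that every $G_S$ belongs to $\mathcal C$.

*Claim. For every $r\ge0$ and $\gamma>0$ there is an $r$-system with $|V|\ge2$ and $\hom(G_\emptyset)\le|V|^\gamma$.*

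For $r=0$ this is the failure of the EH property. To pass from $r$ to $r+1$, take an integer $L\ge1/\gamma$. Take an $r$-system whose exponent is small enough for Lemma 6 with $q=2^r$. Apply that lemma to the graphs $G_S$, with $G_\emptyset$ as the first graph. For $S\subseteq[r]$, define graphs on $[m]$ by
$$\widetilde G_S(i,j)=G_S(x_i,x_j),\qquad \widetilde G_{S\cup\{r+1\}}(i,j)=G_S(z_i,z_j).$$
By (c), $\hom(\widetilde G_\emptyset)\le m^\gamma$.

To check (S1), let $\rho:[m]\to2^{[r+1]}$. Put $w_i=z_i$ if $r+1\in\rho(i)$, and $w_i=x_i$ otherwise. Choose $\sigma$ with $\sigma(w_i)=\rho(i)\cap[r]$. By (a), the map $i\mapsto w_i$ embeds $\widetilde G^\rho$ as an induced subgraph of $G^\sigma$.

Property (S2) is inherited for $c\le r$. For $c=r+1$, suppose $\widetilde G_{\{r+1\}}[X]=\widetilde G_\emptyset[X]$. Together with (a), this shows that *every* choice of $w_i\in\{x_i,z_i\}$, for $i\in X$, induces the graph $\widetilde G_\emptyset[X]$ in $G_\emptyset$. By (b), we can prescribe the adjacency of $v$ to each $w_i$. A copy of $H'$ in $\widetilde G_\emptyset[X]$ would therefore give a copy of $H$ in $G_\emptyset$, which is impossible. This proves the claim.

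**Step 2: a set on which every colour is unavoidable.** Put $r=h+2^hh^4+1$ and $N=2^{2^r}$. Take an $r$-system from the claim with $\gamma=\eta/(2h^N)$. Colour each pair $xy$ by the function
$$S\mapsto G_S(x,y).$$
There are at most $N$ colours.

Let $s_0=\lfloor\hom(G_\emptyset)^{1/\eta}\rfloor+1$ and $s_{j+1}=s_j^h$. Since $s_0\le\hom(G_\emptyset)^{2/\eta}$, we have $s_N\le|V|$. Let $p_j$ be the minimum number of colours on an $s_j$-subset of $V$. Then $1\le p_0\le\dots\le p_N\le N$, so $p_j=p_{j+1}$ for some $j$.

Put $s=s_j$, and choose a set $X$ of size $s^h$ with exactly $p_j$ colours. Let $\Theta$ be this set of colours. Then every $s$-subset of $X$ contains every colour in $\Theta$. We need two facts.

**(A)** *For every $c\in[r]$ there is $\theta_c\in\Theta$ with $\theta_c(\{c\})\ne\theta_c(\emptyset)$.*

Indeed, $|X|^\eta>\hom(G_\emptyset)$, so $G_\emptyset[X]$ contains $H'$. Now apply (S2).

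**(B)** *For any $\phi_1,\dots,\phi_{h-1}\in\Theta$, there are distinct $w_1,\dots,w_h\in X$ such that $w_aw_b$ has colour $\phi_a$ whenever $a<b$.*

To see this, let $Y\subseteq X$ have size at least $s^i$, where $i\ge2$. The pairs in $Y$ of any given colour in $\Theta$ form a graph with no stable set of size $s$. This graph has a vertex of degree at least $|Y|/(s-1)-1\ge s^{i-1}$. Choose that vertex, pass to its neighbourhood, and repeat with the next colour.

**Step 3: building $H$.** Say that $e\in[r]\setminus U$ is *pivotal* for $(\theta,U)$ if $\theta(U\cup\{e\})\ne\theta(U)$.

*Case 1: some pair $(\theta,U)$, with $\theta\in\Theta$ and $U\subseteq[r]$, has at least $h^2$ pivotal elements.*

By (B), choose $w_1,\dots,w_h$ with all pairs coloured $\theta$. Assign a different pivotal element $e_{ab}$ to each unordered pair $ab$ with $H(a,b)\ne\theta(U)$. Let $\sigma(w_a)$ consist of $U$ and the elements assigned to pairs containing $a$.

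Then $\sigma(w_a)\cap\sigma(w_b)$ equals $U\cup\{e_{ab}\}$ when $e_{ab}$ is defined, and equals $U$ otherwise. Hence $G^\sigma(w_a,w_b)=H(a,b)$ for all $a\neq b$.

*Case 2: every such pair has fewer than $h^2$ pivotal elements.*

Choose distinct $c_1,\dots,c_h\in[r]$ uniformly at random. Fix $a\in[h]$, $A\subseteq[h]$ and $b\in[h]\setminus(A\cup\{a\})$. Conditioning on all the choices except $c_b$, we see that $c_b$ is pivotal for $(\theta_{c_a},\{c_i:i\in A\})$ with probability at most $h^2/(r-h)$.

There are at most $2^hh^2$ such events, so some choice avoids all of them. Adding elements one at a time then gives
$$\theta_{c_a}(U)=\theta_{c_a}(U\cap\{c_a\})\qquad\text{for all }a\in[h]\text{ and }U\subseteq\{c_1,\dots,c_h\}.$$

By (B), choose $w_1,\dots,w_h$ with $w_aw_b$ coloured $\theta_{c_a}$ for $a<b$. Put
$$\sigma(w_b)=\{c_b\}\cup\{c_a:a<b,\ H(a,b)\ne\theta_{c_a}(\emptyset)\}.$$
For $a<b$, we have $c_a\in\sigma(w_a)\cap\sigma(w_b)$ exactly when $H(a,b)\ne\theta_{c_a}(\emptyset)$. By (A) and the identity above, $G^\sigma(w_a,w_b)=H(a,b)$.

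In either case, extend $\sigma$ arbitrarily to $V$. Then $G^\sigma$ contains $H$, contradicting (S1). This proves Theorem 2. ∎

## 3. Graphs without a pure blockade

For an integer $D\ge1$, choose $k_0(D)\ge2$ so that
$$\exp(-k/4)\le k^{-10D}/(4k^3)\qquad\text{for all }k\ge k_0(D).$$
From now on, put $M=k^5$ and $n=|G|$.

Call $G$ *$(D,k)$-impure* if $k\ge k_0(D)$, $n\ge M^D$, and $G$ has no $(1/k)$-pure blockade of length $k$ and width at least $M^{-D}n$. To prove that a class is pure, it suffices to find $D$ such that the class has no $(D,k)$-impure member for any $k$.

For disjoint sets $U$ and $B$, the *trace* of $x\in B$ on $U$ is $N(x)\cap U$. The *$U$-atoms* of $B$ are the classes of vertices with equal trace. When $|U|\le M$ and $B\ne\emptyset$, we say that:

- $(U,B)$ is a *fine pair* if every $U$-atom of $B$ has size less than $M^{-D}n$;
- $U$ *scatters* $B$ if every $U$-atom of $B$ has size at most $M^{-4}|B|$.

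A set that scatters $B$ is necessarily nonempty. In Lemmas 7–9, $G$ is $(D,k)$-impure.

**Lemma 7.** *For every blockade $(B_1,\dots,B_k)$ there are an index $i$ and a fine pair $(U,B)$ with*
$$U\subseteq\bigcup_{j\ne i}B_j,\qquad B\subseteq B_i,\qquad |B|\ge|B_i|/2.$$
*In particular, every set $X$ with $|X|\ge k$ contains a fine pair $(U,B)$ with $|B|\ge|X|/M$.*

*Proof.* Sample $k^4$ vertices uniformly and independently from each block. Let $U_i$ consist of the samples from the blocks other than $B_i$, so $|U_i|\le M$. Put $\eta=1/(4k^3)$.

Call an ordered pair $(x,x')\in B_i^2$ *bad* if $x,x'$ have the same trace on $U_i$, but for some $j\ne i$ more than $\eta|B_j|$ vertices of $B_j$ are adjacent to exactly one of them. The expected total number of bad pairs is at most
$$n^2\exp(-\eta k^4)\le\eta(M^{-D}n)^2.$$
Fix samples meeting this bound.

Call a $U_i$-atom of $B_i$ *big* if it has size at least $M^{-D}n$. If the big atoms cover at most half of some $B_i$, take $U=U_i$ and let $B$ be the rest of $B_i$. So suppose they cover more than half of every block.

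Let $\Delta(P,Q)$ be the probability that $G(x,y)\ne G(x',y)$, for independent uniform $x,x'\in P$ and $y\in Q$. If $P\subseteq B_i$ is a big atom, at most an $\eta$ fraction of its ordered pairs are bad. Hence $\Delta(P,B_j)\le2\eta$ for all $j\ne i$.

Independently choose a big atom $P_i$ in each $B_i$, with probability proportional to its size. Then $\mathbb E\,\Delta(P_i,P_j)\le4\eta$ for $i\neq j$. So some choice satisfies
$$\sum_{i\ne j}\Delta(P_i,P_j)\le4k^2\eta=1/k.$$

Let $p$ be the edge density between $P_i$ and $P_j$. Two independent uniform pairs in $P_i\times P_j$ differ in adjacency with probability $2p(1-p)$. Changing one end at a time gives
$$\min\{p,1-p\}\le2p(1-p)\le\Delta(P_i,P_j)+\Delta(P_j,P_i)\le1/k.$$
Thus $(P_1,\dots,P_k)$ contradicts impurity.

For the last assertion, apply the first to $k$ disjoint subsets of $X$ of size $\lfloor|X|/k\rfloor$. ∎

The atoms of a fine pair may be tiny. The next lemma recovers atoms of a prescribed scale.

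**Lemma 8.** *Let $U,B$ be disjoint, with $|U|\le M$. Suppose $0<w<|B|$ and every $U$-atom of $B$ has size at most $w$.*

1. *There are $U'\subseteq U$ and $B'\subseteq B$, with $|B'|\ge|B|/M$, such that $B'$ has at most $2|B|/w$ $U'$-atoms, each of size at most $w$.*
2. *If $w=M^{-4}|B|$, there is a blockade $(B_1,\dots,B_k)$ in $B$ of width greater than $w$ such that, for all $i\ne j$, some vertex of $U$ is complete to $B_i$ and anticomplete to $B_j$.*

*Proof.* Order $U$, and let $U_s$ consist of its first $s$ vertices. Call a $U_s$-atom of $B$ *heavy* if it has size greater than $w$. For each $x\in B$, there is a first $s\ge1$ for which its $U_s$-atom is not heavy. Some value $s$ occurs for at least $|B|/M$ vertices. Let $B'$ be the set of all these vertices, and put $U'=U_s$.

Each $U_s$-atom of $B'$ is one of at most two pieces of a heavy $U_{s-1}$-atom. There are at most $|B|/w$ heavy $U_{s-1}$-atoms. This proves (1).

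In (2), $B'$ has at least $M^3$ atoms, so there are at least $M^3/2$ heavy $U_{s-1}$-atoms. Their traces on $U_{s-1}$ have at most $M$ possible sizes. So at least $M^2/2\geq k$ of these traces have the same size, and are therefore pairwise incomparable under inclusion. Take $k$ of the corresponding atoms. ∎

**Lemma 9.** *If $U$ scatters $Y$, then $Y$ contains a fine pair $(U',B)$ with $|B|\ge M^{-5}|Y|$ such that, for every $u'\in U'$:*

- *some vertex of $U$ is adjacent to $u'$ and anticomplete to $B$;*
- *some vertex of $U$ is nonadjacent to $u'$ and complete to $B$.*

*Proof.* Apply Lemma 7 to the blockade in $Y$ given by Lemma 8(2). Each $u'\in U'$ lies in a block other than the one containing $B$. ∎

**Proof of Theorem 3.** Let $H$ be a chain on $h$ vertices, and put $D=5h+4$. By Theorem 2, it suffices to find $H$ in every $(D,k)$-impure graph.

Use Lemma 7 once and then Lemma 9 repeatedly to obtain fine pairs $(U_i,B_i)$, for $i\in[h]$, with
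$$|B_i|\ge M^{-5i}n,\qquad U_{i+1}\cup B_{i+1}\subseteq B_i.$$
The choice of $D$ ensures that each $U_i$ scatters $B_i$, as Lemma 9 requires.

Choose any $u_h\in U_h$. Working backwards, choose $u_i\in U_i$ by either alternative of Lemma 9, applied to $u_{i+1}$. All of $u_{i+2},\dots,u_h$ lie in $B_{i+1}$. So we can make $u_{i+1}$ the only later neighbour of $u_i$, or its only later non-neighbour, as we wish. This produces $H$. ∎

## 4. Caterpillars

Fix $h\ge1$. Let $T_h$ be the tree consisting of a path $u_1\cdots u_h$ and one leaf $\ell_i$ attached to each $u_i$.

We try to repeat the chain construction while reserving a leaf at every step. This either builds $T_h$ or stops at a fine pair of a special kind. We then show that such pairs allow us to build every tree.

For an integer $a\geq1$, call a fine pair $(U,B)$ *$a$-thin* if there are no $\ell\in B$ and $Y\subseteq B\setminus N[\ell]$ such that $|Y|\ge M^{-a}|B|$ and $U\cap N(\ell)$ scatters $Y$.

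**Lemma 10.** *Let $G$ be $T_h$-free and $(D,k)$-impure. Every set $X$ with $|X|\ge k$ contains an $a$-thin fine pair $(U,B)$ with $|B|\ge M^{-h(a+5)}|X|$.*

*Proof.* By Lemma 7, $X$ contains a fine pair $(U_1,B_1)$ with $|B_1|\ge|X|/M$. If $(U_i,B_i)$ is not $a$-thin, choose witnesses $\ell_i,Y_i$. Apply Lemma 9 to $U_i\cap N(\ell_i)$ and $Y_i$. This gives a fine pair $(U_{i+1},B_{i+1})$ inside $Y_i$, with $|B_{i+1}|\ge M^{-a-5}|B_i|$.

If one of the first $h$ pairs is $a$-thin, we are done. Otherwise choose $u_h\in U_h\cap N(\ell_h)$. Working backwards, choose $u_i\in U_i\cap N(\ell_i)$ adjacent to $u_{i+1}$ and anticomplete to $B_{i+1}$.

The set $B_{i+1}$ contains $\ell_j$ for $j>i$, and $u_j$ for $j>i+1$. Also, $\ell_i$ is anticomplete to $Y_i$, which contains $u_j$ and $\ell_j$ for all $j>i$. So these $2h$ vertices induce $T_h$, a contradiction. ∎

Thinness controls only the non-neighbours of each vertex $\ell$. To attach a leaf to a tree, we need the same control along the edges of the tree. We obtain it by strengthening the induction, so that the tree can avoid any relation that has low complexity and contains few non-edges.

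Let $\mathcal P$ be a partition of $X\subseteq V(G)$. A *$\mathcal P$-relation* is a symmetric set $J\subseteq X^2$ that is a union of products $P\times P'$ with $P,P'\in\mathcal P$. Its *defect* is the number of ordered pairs in $J$ consisting of distinct nonadjacent vertices.

A *copy* of a graph $F$ in $X$ is an injection $V(F)\to X$ preserving adjacency and non-adjacency. It *avoids* $J$ if no two distinct vertices of its image form a pair in $J$.

**Lemma 11.** *For every tree $F$ there is an integer $c\geq1$ such that, for every integer $t\ge0$, there is $D_0=D_0(F,t)$ with the following property. Let $G$ be $T_h$-free and $(D,k)$-impure, where $D\ge D_0$. Suppose that:*

- *$X\subseteq V(G)$ and $|X|\ge M^{-t}n$;*
- *$\mathcal P$ is a partition of $X$ into at most $M^t$ parts;*
- *$J$ is a $\mathcal P$-relation of defect at most $M^{-c}|X|^2$.*

*Then at least $M^{-c}|X|^{|F|}$ copies of $F$ in $X$ avoid $J$.*

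It is essential that $c$ does not depend on $t$.

*Proof.* We use induction on $f=|F|$. For $f=1$, take $c=D_0=1$.

Let $f\ge2$. Choose a leaf $z$ of $F$, with neighbour $p$. Put $F'=F-z$, and let $c'$ be the constant for $F'$. Define
$$a=c'+2,\qquad e=h(a+5),\qquad c=c'+3+(e+3)f.$$
Given $t$, define
$$s=t+(a+4)f+c'+3,\qquad t'=t+s+e+3,\qquad D_0=\max\{t',D_0(F',t')\}.$$

Call $u\in X$ *good* if it is the image of $z$ in at least $M^{1-c}|X|^{f-1}$ copies of $F$ in $X$ that avoid $J$. If at least $|X|/4$ vertices are good, we are done. Suppose otherwise.

**Step 1: a thin pair with no good vertices.** Call $u\in X$ *noisy* if it has more than $4M^{-c}|X|$ non-neighbours $x\ne u$ with $(u,x)\in J$. At most $|X|/4$ vertices are noisy. So at least $|X|/2\ge k$ vertices are neither good nor noisy. By Lemma 10, they contain an $a$-thin fine pair $(U,B)$ with
$$|B|\ge M^{-e-1}|X|.$$

Delete from $B$ each vertex $x$ for which some $u\in U$ is nonadjacent to $x$ and satisfies $(u,x)\in J$. This deletes at most $4M^{1-c}|X|\le|B|/2$ vertices. The remaining set $B_0$ satisfies
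$$u\in U,\quad x\in B_0,\quad ux\notin E(G)\quad\Longrightarrow\quad(u,x)\notin J.\tag{1}$$

Put $w=M^{-s}|B|$. Since $D\ge t'$, we have $M^{-D}n\le w<|B_0|$. By Lemma 8(1), there are $U'\subseteq U$ and $X'\subseteq B_0$ such that
$$|X'|\ge\frac{|B|}{2M}\ge M^{-e-3}|X|,\tag{2}$$
and $X'$ has at most $2M^s$ $U'$-atoms, each of size at most $w$.

**Step 2: enlarging the relation.** For $\ell,x\in X'$, write $\ell\to x$ if the $(U'\cap N(\ell))$-atom of $B$ containing $x$ has size at most $M^{-a-4}|B|$. Whether $\ell\to x$ holds depends only on the traces of $\ell$ and $x$ on $U'$.

For each $\ell\in X'$, the set
$$Y=\{x\in X'\setminus N[\ell]:\ell\to x\}$$
has size less than $M^{-a}|B|$. Otherwise every $(U\cap N(\ell))$-atom of $Y$ would have size at most $M^{-a-4}|B|\le M^{-4}|Y|$, contradicting thinness.

Let $\mathcal P'$ be the common refinement on $X'$ of $\mathcal P$ and the partition into $U'$-atoms. It has at most $2M^{t+s}\le M^{t'}$ parts. Define
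$$J'=\{(x,y)\in (X')^2:\ (x,y)\in J,\ \text{or }x\to y,\ \text{or }y\to x\}.$$
This is a $\mathcal P'$-relation. By (2), its defect is at most
$$M^{-c}|X|^2+2M^{-a}|B||X'|\le\big(M^{2e+6-c}+4M^{1-a}\big)|X'|^2\le M^{-c'}|X'|^2.$$
Also $|X'|\ge M^{-t'}n$. By induction, the set $\Phi$ of copies of $F'$ in $X'$ that avoid $J'$ satisfies
$$|\Phi|\ge M^{-c'}|X'|^{f-1}.\tag{3}$$

**Step 3: at least half of these copies extend.** Put $\varphi,\psi\in\Phi$ in the same *class* if:

- they agree on $F'-p$;
- $\varphi(p)$ and $\psi(p)$ lie in the same part of $\mathcal P$;
- $\varphi(p)$ and $\psi(p)$ have the same trace on $U'\cap N(\ell)$ for every $\ell\in\varphi(F'-p)$.

Since $\varphi$ avoids $J'$, no $\ell\in\varphi(F'-p)$ satisfies $\ell\to\varphi(p)$. So for each such $\ell$, the vertex $\varphi(p)$ lies in one of the at most $M^{a+4}$ $(U'\cap N(\ell))$-atoms of $B$ that have size greater than $M^{-a-4}|B|$. The number of classes is therefore at most
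$$|X'|^{f-2}M^{t+(a+4)f}.$$

Call $\varphi$ *least* if the trace of $\varphi(p)$ on $U'$ is contained in that of $\psi(p)$ for every $\psi$ in its class. All least members of a class send $p$ into the same $U'$-atom of $X'$. So each class has at most $w\le M^{2-s}|X'|$ least members. By (3) and the choice of $s$, the total number of least copies is at most
$$M^{-c'-1}|X'|^{f-1}\le|\Phi|/2.$$

Suppose $\varphi$ is not least. Then there are $\psi$ in its class and $u\in U'$ adjacent to $\varphi(p)$ but not to $\psi(p)$. For each $\ell\in\varphi(F'-p)$, these two vertices have the same trace on $U'\cap N(\ell)$, so $u\notin N(\ell)$. Thus $z\mapsto u$ extends $\varphi$ to a copy of $F$.

This copy avoids $J$. Indeed, (1) gives $(u,\ell)\notin J$ for all $\ell\in\varphi(F'-p)$, and also $(u,\psi(p))\notin J$. Since $\varphi(p)$ and $\psi(p)$ lie in the same part of $\mathcal P$, it follows that $(u,\varphi(p))\notin J$. The remaining pairs lie outside $J$ because $\varphi$ avoids $J'$.

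As $|U'|\le M$, some $u\in U'$ extends at least
$$\frac{|\Phi|}{2M}\ge M^{-c'-2}|X'|^{f-1}\ge M^{1-c}|X|^{f-1}$$
copies in this way. This vertex is good, contrary to the choice of $U$. ∎

**Proof of Theorem 1.** Let $D=D_0(T_h,0)$. Suppose some $T_h$-free graph $G$ is $(D,k)$-impure. Apply Lemma 11 with $F=T_h$, $t=0$, $X=V(G)$, $\mathcal P=\{X\}$ and $J=\emptyset$. It gives a copy of $T_h$ in $G$, a contradiction.

So the class of $T_h$-free graphs is pure, and $T_h$ has the EH property by Theorem 2.

Every disjoint union of caterpillars is an induced subgraph of a graph obtained from some $T_h$ by substituting stable sets for $\ell_1,\dots,\ell_h$. The substitution theorem completes the proof. ∎

## 5. What remains open

The caterpillars are exactly the trees with no induced $S_{2,2,2}$. The proof above does not cover $S_{2,2,2}$ itself, because Lemma 10 reserves only a single vertex at each step, rather than a longer branch. For this tree, and for every other graph, Theorem 2 reduces the conjecture to proving purity.

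## References

1. N. Alon, J. Pach, J. Solymosi, Ramsey-type theorems with forbidden subgraphs, *Combinatorica* 21 (2001).
2. M. Bucić, J. Fox, H. T. Pham, Equivalence between Erdős–Hajnal and polynomial Rödl and Nikiforov conjectures, preprint (2024).
3. M. Bucić, T. Nguyen, A. Scott, P. Seymour, Induced subgraph density. I. A loglog step towards Erdős–Hajnal, *IMRN* (2024).
4. M. Chudnovsky, R. Kim, S. Oum, P. Seymour, Unavoidable induced subgraphs in large graphs with no homogeneous sets, *J. Combin. Theory Ser. B* 118 (2016).
5. M. Chudnovsky, S. Safra, The Erdős–Hajnal conjecture for bull-free graphs, *J. Combin. Theory Ser. B* 98 (2008).
6. M. Chudnovsky, A. Scott, P. Seymour, S. Spirkl, Pure pairs. I. Trees and linear anticomplete pairs, *Adv. Math.* 375 (2020).
7. M. Chudnovsky, A. Scott, P. Seymour, S. Spirkl, Erdős–Hajnal for graphs with no 5-hole, *Proc. London Math. Soc.* 126 (2023).
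8. P. Erdős, A. Hajnal, Ramsey-type theorems, *Discrete Appl. Math.* 25 (1989).
9. J. Fox, J. Pach, A. Suk, Erdős–Hajnal conjecture for graphs with bounded VC-dimension, *Discrete Comput. Geom.* 61 (2019).
10. A. Gyárfás, Problems from the world surrounding perfect graphs, *Zastos. Mat.* 19 (1987).
11. S. Huang, Y. Ju, Y. Zhou, Erdős–Hajnal conjecture beyond five-vertex graphs, arXiv:2606.06258.
12. S. Huang, Y. Zhou, Y. Zhou, The Erdős–Hajnal property for paths, arXiv:2611.01963.
13. A. Liebenau, M. Pilipczuk, P. Seymour, S. Spirkl, Caterpillars in Erdős–Hajnal, *J. Combin. Theory Ser. B* 136 (2019).
14. T. H. Nguyen, Erdős–Hajnal for excluding paths, arXiv:2610.24887.
15. T. Nguyen, A. Scott, P. Seymour, Induced subgraph density. IV. New graphs with the Erdős–Hajnal property, *Trans. Amer. Math. Soc.* (2026).
16. T. Nguyen, A. Scott, P. Seymour, Induced subgraph density. VI. Bounded VC-dimension, arXiv:2312.15572.
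17. T. Nguyen, A. Scott, P. Seymour, Induced subgraph density. VII. The five-vertex path, *Proc. London Math. Soc.* 132 (2026).
18. V. Rödl, On universality of graphs with uniformly distributed edges, *Discrete Math.* 59 (1986).
19. V.-H. Tran, T. M. Nguyen, The Erdős–Hajnal property for the six-vertex graph with edge set $\{ab,bc,cd,de,af,bf,df\}$, arXiv:2608.28551.
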